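\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Hi}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\p}{\mathsf p}
\newcommand{\vev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
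\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Level quantization and operator realizations of star products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide which star products on a closed symplectic manifold $M$ are asymptotic expansions of operator products, and for which values of Planck's constant. A Hermitian star product with characteristic class $\theta$ can be realized in $C^*$-algebras up to errors $O(\hbar^{N+1})$ if and only if the periods of $\theta-c_1(M)/2$ on $\pi_2(M)$ are integers up to errors $O(\hbar^{N-1})$. No trace or finiteness hypothesis is made. The obstruction resembles level quantization in the one-dimensional Chern-Simons theory of Grady, Li and Li, whose quantum master equation is Fedosov's equation. The canonical trace map yields a Stone-von Neumann theorem: a realization to all orders is determined by an asymptotic projective representation of $\pi_1(M)$, and its dimension is computed by the algebraic index.
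\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The formal deformation quantization of a symplectic manifold $(M,\omega)$ is well understood. Star products in the sense of \cite{BFFLS} exist, Fedosov's construction \cite{Fed} produces all of them up to isomorphism, and they are classified by a series
\[
\theta=\frac{1}{2\pi\hbar}\,[\omega+\hbar\omega_1+\hbar^2\omega_2+\cdots]
\]
with coefficients in $H^2(M)$. In that theory $\hbar$ is an indeterminate. The program of strict quantization \cite{Rieffel,Landsman} asks for $C^*$-algebras $A_\hbar$, indexed by numerical values of $\hbar$, and for maps $Q_\hbar:C^\infty(M)\to A_\hbar$. The two theories meet when
\[
Q_\hbar(f)\,Q_\hbar(g)\sim Q_\hbar(f\star g)\qquad\text{as }\hbar\to0 .
\]
Which star products arise in this way, and along which values of $\hbar$?

Path integrals suggest an answer. The action of a contractible loop in $M$ is the area of a disc bounding it, so it is defined only up to periods on $\pi_2(M)$. The one-loop determinant adds a sign ambiguity governed by $c_1(M)$. One therefore expects that the \emph{level} $\theta-\frac12c_1(M)$ must be integral on spheres, and that nothing else is required. This is only a heuristic, since an abstract family of $C^*$-algebras comes with no line bundle and no path integral.

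Most earlier work concerns existence. Under integrality conditions on all of $H_2(M)$, operators are provided by Karasev and Maslov \cite{KM}, by Fedosov \cite[Chapter 7]{Fedbook}, and by Berezin-Toeplitz theory \cite{BMS,ILMM}. Natsume, Nest and Peter \cite{NNP} allow $\hbar$ to range over an interval when $\pi_2(M)=0$ and $\pi_1(M)$ is exact. Hawkins \cite{Haw05} treats K\"ahler manifolds whose form becomes exact on the universal cover. H.~Li \cite{Li} showed that there is no obstruction if only the Poisson bracket is prescribed.

Less is known about necessity. Fedosov \cite{Fedbook} derives integrality from his index theorem, assuming that the operator trace reproduces the formal trace. That assumption excludes examples as basic as the irrational noncommutative torus. Hawkins \cite{Haw08} removed it for $M=S^2$, where he showed that matching the star product to second order already forces $\hbar$ to be quantized. To our knowledge the general case has remained open.

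In this paper we answer the question for every closed symplectic manifold and to every order $1\le N\le\infty$. Theorem \ref{thm-main} states that
\[
\boxed{\ \star\text{ is realized by operators modulo }\hbar^{N+1}\iff
\theta-\tfrac12c_1(M)\text{ is integral on }\pi_2(M)\text{ modulo }\hbar^{N-1}.\ }
\]
In particular, for $N\geq2$ some star product on $M$ can be realized for all small $\hbar$ exactly when $\omega$ vanishes on $\pi_2(M)$.

The argument has a parallel in the work of Grady, Li and Li \cite{GLL}. They use Fedosov's one-form $\gamma$ as the vertex of a one-dimensional Chern-Simons theory. Fedosov's equation becomes the quantum master equation, and the partition function is exact at one loop. We feed $\gamma$ into a given family of operators. This produces Wilson lines, which are honest unitary operators at each value of $\hbar$. Fedosov's equation computes their variation under homotopy. On vacuum vectors the variation is a scalar, namely the constant term of that equation plus a single one-loop term (Proposition \ref{prop-wilson}). Sweeping out a sphere by loops gives integrality. For the converse we use the same equation to identify a formal Fock module with the lowest Landau level on the universal cover.

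The canonical trace map, also constructed in \cite{GLL}, enters in the question of uniqueness. Integrating vacuum projections against its density gives a resolution of the identity. We deduce in Theorem \ref{thm-SvN} that a realization to all orders is determined by the action of the Wilson loops on one vacuum space $V_\hbar$, and that in finite dimensions its Hilbert space satisfies
\[
\frac{\dim\Hi_\hbar}{\dim V_\hbar}=\int_Me^{\theta}\hat A(M)+O(\hbar^\infty).
\]
For simply connected $M$, every such realization is a multiple of a single one. Uniqueness results of this kind, at finite order, were proved for $S^2$ and $T^2$ by Ioos, Kazhdan and Polterovich \cite{IKP}.

Two points delimit the results. We assume that each $Q_\hbar$ is continuous for the $C^\infty$ topology. Also, our statements concern the limit $\hbar\to0$. They give continuous fields of $C^*$-algebras when the set of values of $\hbar$ is discrete, but we do not address continuity of the norms at positive $\hbar$.

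\medskip
\noindent\textbf{Conventions}
\begin{itemize}
\item $(M,\omega)$ is closed and connected, of dimension $2n>0$. Functions are complex valued. In Darboux coordinates $\omega=\sum dx^j\wedge dx^{n+j}$ and $\{x^j,x^{n+j}\}=1$. Forms with values in a bundle $E$ are denoted by $\A^\bullet_M(E)$.
\item A star product $f\star g=\sum\hbar^kC_k(f,g)$ is bidifferential, has unit $1$, and satisfies
\[
C_0(f,g)=fg,\qquad [f,g]_\star=i\hbar\{f,g\}+O(\hbar^2),\qquad \overline{f\star g}=\bar g\star\bar f .
\]
\item $\Lambda\subset(0,1]$ is a set accumulating at $0$. All estimates refer to $\hbar\to0$ in $\Lambda$, assertions are made for small $\hbar$, and the subscript $\hbar$ is often dropped.
\item A family is \emph{moderate} if it is $O(\hbar^{-k})$ for some $k$, and \emph{negligible} if it is $O(\hbar^k)$ for all $k$. We write $\approx$ for equality up to a negligible family.
\item A formal series with smooth coefficients is evaluated on $\Lambda$ through a fixed Borel sum, chosen real or closed when the series is. The choice matters only up to $\approx$.
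\end{itemize}

\section{Fedosov's equation and level quantization}\label{sec-level}

In this section we state the main theorem and prove that integrality is necessary. We first lift Fedosov's data from the Weyl bundle to functions on $M\times M$, where a family of operators can act on them.

\subsection{Weyl bundle and Fedosov's connection}\label{sec-weyl}

The fiber of the Weyl bundle $\W$ at $p$ consists of formal series in $\hbar$ and $y\in T_pM$, with the Moyal product $\star$. The \emph{weight} of $y$ is $1$ and that of $\hbar$ is $2$. A connection $\nabla$ preserving $\omega$ acts on $\W$, and $\nabla^2=\frac i\hbar[R,-]_\star$ for a unique two-form $R$ quadratic in $y$.

We recall the results of \cite{Fed,Fedbook}. Let $\nabla$ be torsion-free and let $\omega_\hbar=\omega+\sum_{k\ge1}\hbar^k\omega_k$ be a series of real closed two-forms. There is a real $\gamma=\omega(y,dx)+r\in\A^1_M(\W)$, with $r$ of weight at least $3$, such that
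\begin{equation}\label{eq-fedosov}
R+\nabla\gamma+\frac i\hbar\,\gamma\star\gamma=-\omega_\hbar .
\end{equation}
Up to normalization, this is the equation identified in \cite{GLL} with the quantum master equation. The connection $D=\nabla+\frac i\hbar[\gamma,-]_\star$ is flat. Each function $f$ extends uniquely to a flat section $\hat f$ with $\hat f|_{y=0}=f$, and $f\star g=(\hat f\star\hat g)|_{y=0}$ is a star product.

Every star product is isomorphic to one of these by a series $\mathrm{id}+\sum_{k\geq1}\hbar^kT_k$ of real differential operators. The isomorphism class is determined by $\theta=[\omega_\hbar]/2\pi\hbar$ and determines it \cite{NT,BCG,Neumaier}.

Both $r$ and $\hat f$ are built by a recursion on the weight, from which one reads off two facts.
\begin{itemize}
\item[(F1)] The weight $m$ part of $\hat f$ is a differential operator of order at most $m$ in $f$. Its top order part is the $m$-th Taylor term of $f$.
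\item[(F2)] Adding $\hbar^N\sum t_j\eta_j$ to $\omega_\hbar$ changes $r$ and $\hat f$ only in weights above $2N$, so it changes $\star$ by $O(\hbar^{N+1})$. In each weight the dependence on the $t_j$ is polynomial.
\end{itemize}

\subsection{Realizations}

\begin{defn}\label{defn-real}
Let $N\ge1$. A \emph{realization of order $N$} of $\star$ over $\Lambda$ consists of Hilbert spaces $\Hi_\hbar\neq0$ and continuous linear maps $Q_\hbar:C^\infty(M)\to B(\Hi_\hbar)$, $\hbar\in\Lambda$, such that $Q_\hbar(1)=1$, $Q_\hbar(\bar f)=Q_\hbar(f)^*$, and for all $f,g$
\[
\|Q_\hbar(f)\|=O(1),\qquad
\Big\|Q_\hbar(f)Q_\hbar(g)-\sum_{k\le N}\hbar^kQ_\hbar(C_k(f,g))\Big\|=O(\hbar^{N+1}).
\]
It has \emph{order $\infty$} if it has order $N$ for every $N$.
\end{defn}

This covers maps into arbitrary unital $C^*$-algebras, which can be represented faithfully. We shall see in Proposition \ref{prop-vacuum} that $\|Q_\hbar(f)\|\to\sup|f|$ automatically. So for discrete $\Lambda$ the $C^*$-algebras generated by the $Q_\hbar(f)$, together with $C(M)$ at $\hbar=0$, form a continuous field.

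\begin{thm}\label{thm-main}
Let $\star$ have class $\theta=[\omega_\hbar]/2\pi\hbar$. Then $\star$ has a realization of finite order $N$ over $\Lambda$ if and only if for every $S\in\pi_2(M)$
\begin{equation}\tag{$\mathrm L_N$}
\dist\Big(\frac1{2\pi\hbar}\int_S(\omega+\hbar\omega_1+\dots+\hbar^{N-1}\omega_{N-1})-\frac12\int_Sc_1(M),\ \Z\Big)=O(\hbar^{N-1}).
\end{equation}
It has a realization of order $\infty$ if and only if $(\mathrm L_N)$ holds for all $N$.
\end{thm}

Necessity is proved in this section and sufficiency in Section \ref{sec-landau}. By Lemma \ref{lem-borel}, realizations can be transported along isomorphisms of star products. We may therefore assume that $\star$ is a Fedosov product.

\subsection{The vacuum}

Choose an almost complex structure $J$ compatible with $\omega$, and a unitary connection on $TM$. On $\W$ it differs from the torsion-free connection by $\frac i\hbar$ times the commutator with a quadratic one-form. Absorbing this form into $\gamma$ changes neither $D$ nor equation \eqref{eq-fedosov}. From now on $\nabla$ is the unitary connection, $R$ is its curvature, and $\gamma=\omega(y,dx)$ modulo weight at least $2$.

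Let $z^1,\dots,z^n$ be complex linear coordinates on $T_pM$ with $[z^j,\bar z^k]_\star=\hbar\delta^{jk}$. Put
\[
\I=\sum_j\W\star z^j,\qquad \bar\I=\sum_j\bar z^j\star\W,\qquad \mathsf n=\sum_j\bar z^j\star z^j .
\]
Normal ordering gives $\W=\C[[\hbar]]\oplus(\I+\bar\I)$. The \emph{vacuum expectation} $\vev{-}$ is the projection to the first summand. All these objects are parallel for $\nabla$.

Let $(F^j_k)$ be the curvature matrix of $(TM,J,\nabla)$ and let $c_1(\nabla)=\frac i{2\pi}\sum F^j_j$. Then $R=-i\sum F^j_k\bar z^jz^k$. Since $\bar z^jz^k=\bar z^j\star z^k+\frac\hbar2\delta^{jk}$, we find
\begin{equation}\label{eq-oneloop}
R+\pi\hbar\,c_1(\nabla)=-i\sum F^j_k\,\bar z^j\star z^k\ \in\ \A^2_M(\I\cap\bar\I).
\end{equation}
Thus the Chern form is produced by the one-loop graph with the single vertex $R$.

\begin{defn}
The \emph{level form} is $\kappa=\dfrac{\omega_\hbar}{2\pi\hbar}-\dfrac12c_1(\nabla)$.
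\end{defn}

\subsection{From the Weyl bundle to functions}

Let $\B=C^\infty(M\times M)[[\hbar]]$. We view $F\in\B$ as a family $F_p=F(p,-)$, multiply by $\star$ in the second variable, and write $d$ for the de Rham differential in $p$. Define
\[
j:\B\to\A^0_M(\W),\qquad (jF)(p)=\widehat{F_p}(p),
\]
and extend $j$ to differential forms in $p$. It is a $C^\infty(M)[[\hbar]]$-linear homomorphism commuting with conjugation. Each $\widehat{F_p}$ is flat, so the chain rule gives $j\circ d=D\circ j$.

\begin{lem}
The map $j$ is onto. Its kernel $\B_\infty$ consists of the series whose coefficients vanish to infinite order along the diagonal.
\end{lem}
\begin{proof}
Say that $\sum\hbar^lF_l$ has weight at least $k$ if each $F_l$ vanishes to order $k-2l$ along the diagonal. By (F1), $j$ preserves weights and is an isomorphism on associated graded spaces. Now apply Borel's lemma.
\end{proof}

We fix the following lifts:
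\begin{itemize}
\item a real $\B$-valued one-form $\Gamma$ with $j\Gamma=\gamma$;
\item elements $b_1,\dots,b_m$ whose images are complex linear in $y$ and span the complex linear forms at every point;
\item a real $H=b_0$ with $jH=\mathsf n$, whose leading coefficient $H_0$ is positive off the diagonal.
\end{itemize}
The last condition is arranged by a cutoff, because $H_0=|z|^2+O(|z|^3)$ near the diagonal. Let $I=j^{-1}\A^0_M(\I)$, a left ideal of $\B$.

\begin{lem}\label{lem-ideal}
\begin{enumerate}
\item $I$ is generated by $b_0,\dots,b_m$. There are $G_\alpha,G_\alpha'\in\B$ with
\begin{equation}\label{eq-ladder}
[H,b_\alpha]_\star=-\hbar b_\alpha+\hbar\, G_\alpha\star H\star H\quad(\alpha\ge1),\qquad
H=\sum_{\alpha\ge1}G'_\alpha\star b_\alpha+G_0\star H\star H .
\end{equation}
\item The operator $\partial=d-\frac i\hbar[\Gamma,-]_\star$ maps $I$ to $I$-valued one-forms.
\item The two-form $d\Gamma-\frac i\hbar\Gamma\star\Gamma+2\pi\hbar\kappa$ takes values in $I$.
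\end{enumerate}
\end{lem}
\begin{proof}
Division by $H_0$ preserves the functions vanishing to infinite order along the diagonal. Solving $F=G\star H$ order by order in $\hbar$ gives $\B_\infty=\B_\infty\star H=\B_\infty\star H\star H$. The $jb_\alpha$ with $\alpha\geq1$ generate $\A^0_M(\I)$, and $[\mathsf n,z^k]_\star=-\hbar z^k$. Since commutators in $\B$ are divisible by $\hbar$, this proves (1).

Part (2) follows from $j\circ\partial=\nabla\circ j$. For (3), equation \eqref{eq-fedosov} gives
\begin{equation}\label{eq-curv}
j\Big(d\Gamma-\frac i\hbar\Gamma\star\Gamma\Big)=D\gamma-\frac i\hbar\gamma\star\gamma
=\nabla\gamma+\frac i\hbar\gamma\star\gamma=-\omega_\hbar-R,
\end{equation}
and we conclude by \eqref{eq-oneloop}.
\end{proof}

\subsection{Wilson lines}

Let $Q$ be a realization of finite order $N$. For $F\in\B$ let $Q(F)$ be the smooth operator-valued function $p\mapsto Q_\hbar(F_p)$. By Lemma \ref{lem-baire}, uniformly on $M$,
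\[
Q(F)=O(1),\qquad Q(F)Q(G)=Q(F\star G)+O(\hbar^{N+1}),\qquad dQ(F)\approx Q(dF).
\]

\begin{defn}
Let $\nabla^Q=d-\frac i\hbar Q(\Gamma)$, a unitary connection on $M\times\Hi$. The \emph{Wilson line} of a path $c:[0,1]\to M$ is its parallel transport
\[
U_c=\sum_{k\ge0}\Big(\frac i\hbar\Big)^k\int_{1>t_1>\dots>t_k>0}c^*Q(\Gamma)(t_1)\cdots c^*Q(\Gamma)(t_k).
\]
\end{defn}

As in \cite{GLL}, we integrate copies of the vertex over configuration spaces of the worldline. Here the operator product takes the place of the propagator, and the series converges.

For a unit vector $\psi$ put
\[
\nu_p(\psi)=\sum_{\alpha=0}^m\|Q(b_\alpha)(p)\psi\| .
\]
By Lemma \ref{lem-ideal}(1), for each $F\in I$ we have
\begin{equation}\label{eq-nu}
\|Q(F)(p)\psi\|\le C_F\big(\nu_p(\psi)+\hbar^{N+1}\big).
\end{equation}
A family of unit vectors is a \emph{vacuum at $p$} if $\nu_p(\psi)=O(\hbar^N)$.

\begin{prop}\label{prop-wilson}
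\begin{enumerate}
\item We have $\nu_{c(1)}(U_c\psi)\le C(\nu_{c(0)}(\psi)+\hbar^N)$, where $C$ depends only on an upper bound for the length of $c$.
\item Let $c_s(t)$ be a smooth family of paths starting at $p$. Let $\psi$ be a vacuum at $p$, and let $\Psi(s,t)$ be its transport along $c_s$ up to time $t$. Then
\[
\nabla^Q_s\Psi(s,1)=2\pi i\Big(\int_0^1\kappa(\partial_tc,\partial_sc)\,dt\Big)\Psi(s,1)+O(\hbar^{N-1}).
\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) If $\psi(t)$ is parallel along $c$, then
\[
\nabla^Q_t\big(Q(b_\alpha)\psi(t)\big)=Q\big(\partial b_\alpha(\dot c)\big)\psi(t)+O(\hbar^N|\dot c|).
\]
By Lemma \ref{lem-ideal}(2) and \eqref{eq-nu}, the right side has norm at most $C|\dot c|\big(\nu_{c(t)}(\psi(t))+\hbar^N\big)$. The connection is unitary, so Gronwall's inequality gives the claim.

(2) The curvature of $\nabla^Q$ is
\[
-\frac i\hbar\,Q\Big(d\Gamma-\frac i\hbar\Gamma\star\Gamma\Big)+O(\hbar^{N-1}).
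\]
By (1), $\Psi(s,t)$ is a vacuum uniformly in $s$ and $t$. By Lemma \ref{lem-ideal}(3), the curvature acts on it as $2\pi i\kappa+O(\hbar^{N-1})$. Since $\nabla_t^Q\Psi=0$, we get
\[
\nabla^Q_t\Big(\nabla^Q_s\Psi-2\pi i\Big(\int_0^t\kappa(\partial_tc,\partial_sc)\Big)\Psi\Big)=O(\hbar^{N-1}).
\]
The expression in the outer parentheses vanishes at $t=0$. Integrate in $t$.
\end{proof}

\subsection{Existence of vacua}

Write $A_p=Q(H)(p)$. In the next lemma $B$ is a bounded family of operators with
\[
B\ge0,\qquad 0\in\spec B,\qquad [B,Q(f)]=O(\hbar^{N+1})\ \text{ for all }f .
\]
Only the case $B=0$ is needed before Section \ref{sec-trace}.

\begin{lem}\label{lem-ladder}
\begin{enumerate}
\item $A_p\ge-o(1)$ uniformly in $p$, and $\min_p\min\spec(A_p+B)\to0$.
\item Suppose that $\lambda\le\min\spec(A_p+B)+\frac34\hbar$, and that $\psi$ is a unit vector with $\|(A_p+B-\lambda)\psi\|\le\hbar^{N+1}$. Then
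\[
\nu_p(\psi)\le C\big(\|A_p^2\psi\|+\hbar^N\big).
\]
\item There is $\epsilon>0$ such that, if moreover $B=0$ and $|\lambda|\le\epsilon$, then $|\lambda|+\nu_p(\psi)\le C\hbar^N$.
\end{enumerate}
The constants do not depend on $p$, $\lambda$ or $\psi$.
\end{lem}
\begin{proof}
(1) If $F\in C^\infty(M\times M)$ is strictly positive, then
\begin{equation}\label{eq-pos}
Q(F)=Q(\sqrt F)^2+O(\hbar)\ge-O(\hbar).
\end{equation}
Taking $F=H_0+\delta$ with $\delta>0$ gives the lower bound. Next choose finitely many points $p_k$ and real functions $\chi_k$ with $\sum\chi_k^2=1$ and $H_0(p_k,-)<\delta$ on the support of $\chi_k$. Take a unit vector $\phi$ with $\|B\phi\|\le\hbar$ and put $\phi_k=Q(\chi_k)\phi$. Then $\sum\|\phi_k\|^2=1+O(\hbar)$, and \eqref{eq-pos} gives
\[
\sum_k\big((A_{p_k}+B)\phi_k,\phi_k\big)=\Big(Q\Big(\sum_k\chi_k^2H_0(p_k,-)\Big)\phi,\phi\Big)+O(\hbar)\le\delta+O(\hbar).
\]
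As $\delta$ is arbitrary, (1) follows.

(2) Evaluate everything at $p$. For $\alpha\ge1$ the first identity in \eqref{eq-ladder} gives
\[
(A_p+B-\lambda+\hbar)\,Q(b_\alpha)\psi=\hbar\,Q(G_\alpha)A_p^2\psi+O(\hbar^{N+1}).
\]
The operator in parentheses is at least $\hbar/4$, which bounds $\|Q(b_\alpha)\psi\|$ as claimed. The second identity in \eqref{eq-ladder} then bounds $\|A_p\psi\|$.

(3) Here $\|A_p^2\psi\|\le|\lambda|\,\nu_p(\psi)+O(\hbar^{N+1})$ and $|\lambda|\le\nu_p(\psi)+\hbar^{N+1}$. Take $\epsilon=1/(2C)$, with $C$ as in (2).
\end{proof}

\begin{prop}\label{prop-vacuum}
There is a vacuum at every point of $M$, with uniform constants. Moreover $\|Q_\hbar(f)\|\to\sup|f|$ for every $f$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem-ladder}(3) at a point $p_\hbar$ minimizing $\min\spec A_p$, with $\lambda$ equal to this minimum and $\psi$ an approximate eigenvector. Then transport $\psi$ along minimizing geodesics, using Proposition \ref{prop-wilson}(1).

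View $f$ as an element of $\B$ independent of $p$. Then $f-\vev{\hat f}\in I+\bar I$. So a vacuum at $p$ satisfies $(Q(f)\psi,\psi)=f(p)+O(\hbar)$, which bounds $\|Q(f)\|$ from below. For the upper bound apply \eqref{eq-pos} to $\sup|f|^2+\delta-|f|^2$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm-main}]
Represent $S$ by a smooth family of loops $c_s$ based at $p$, with $c_0$ and $c_1$ constant. Let $\psi$ be a vacuum at $p$. In Proposition \ref{prop-wilson}(2) the endpoint does not move, so $\nabla^Q_s=\partial_s$ there. The form $\kappa$ is real, and integration in $s$ gives
\[
\psi=U_{c_1}\psi=e^{\pm2\pi i\int_S\kappa}\,U_{c_0}\psi+O(\hbar^{N-1})=e^{\pm2\pi i\int_S\kappa}\,\psi+O(\hbar^{N-1}).
\]
This is $(\mathrm L_N)$.
\end{proof}

\section{Landau levels and existence}\label{sec-landau}

In this section we prove that integrality is sufficient. The Hilbert space is the lowest spectral cluster of a Bochner Laplacian, as in \cite{GU,ILMM,Kord}, taken on the universal cover as in \cite{NNP,Haw05}. The work lies in obtaining a prescribed star product, with line bundles that need not be powers of a fixed one. For this we extend Fedosov's connection to a Fock module, a device used for K\"ahler manifolds in \cite{CLL}.

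We first assume that $(\mathrm L_N)$ holds for all $N$.

\subsection{The magnetic Laplacian}

The image of $\pi_2(M)$ in $H_2(M;\R)$ is a lattice in its span. Choose a basis of it and dual real closed two-forms $\eta_j$. By adding negligible multiples of the $\eta_j$ to the Borel sum of $\kappa$, we make all its spherical periods integers. Let $\widetilde M$ be the universal cover. Since $H_2(\widetilde M;\Z)=\pi_2(M)$, there is a Hermitian line bundle $L_\hbar\to\widetilde M$ with a unitary connection $\nabla^L$ of curvature $2\pi i\kappa$.

For a complex vector field $X$ on $M$, let $\p_X=i\hbar\nabla^L_X$ act on sections of $L_\hbar$. It is $C^\infty(M)$-linear in $X$, and
\begin{equation}\label{eq-rel}
[\p_X,f]=i\hbar\,Xf,\qquad[\p_X,\p_Y]=i\hbar\,\p_{[X,Y]}-2\pi i\hbar^2\kappa(X,Y).
\end{equation}

\begin{defn}
Let $\D$ be the algebra generated by $C^\infty(M)((\hbar))$ and symbols $\p_X$, linear in $X$ over functions, subject to \eqref{eq-rel}. Let $\D_k$ be spanned by the monomials
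\[
\hbar^jf\,\p_{X_1}\cdots\p_{X_l},\qquad f\in C^\infty(M)[[\hbar]],\quad j\in\Z,\quad 2j+l\ge k .
\]
We write $\hat\D=\bigcup\hat\D_k$ for the completion, and $*$ for the formal adjoint with respect to $\omega^n$.
\end{defn}

An element of $\D$ defines a family of differential operators on $L_\hbar$, up to monomials with negligible coefficients.

Let $\Delta=\hbar^2(\nabla^L)^*\nabla^L$. It is essentially self-adjoint, because $\widetilde M$ is complete. After the metric is divided by $\hbar$, the pair $(\widetilde M,L_\hbar)$ has bounded geometry uniformly in $\hbar$, and its Bochner Laplacian is $\Delta/\hbar$. Summing interior elliptic estimates over unit balls \cite{Shubin}, we obtain for each $P\in\D_k$ an integer $l$ with
\begin{equation}\label{eq-elliptic}
\|Pu\|\le C\hbar^{k/2}\,\|(1+\Delta/\hbar)^lu\| .
\end{equation}

Choose vector fields $Z_\alpha$ of type $(1,0)$ by multiplying local unitary frames by functions $\chi_k$ with $\sum\chi_k^2=1$. Put $a_\alpha=\p_{Z_\alpha}$ and $\square=\frac12(\Delta-n\hbar)$. By \eqref{eq-rel},
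\begin{equation}\label{eq-box}
\square\equiv\sum_\alpha a_\alpha^*a_\alpha\pmod{\D_3}.
\end{equation}

\begin{defn}
Let $\Pi$ be the spectral projection of $\square$ for $(-\infty,\hbar/2]$, and let $\Hi_\hbar$ be its range.
\end{defn}

By \eqref{eq-elliptic}, $P\Pi=O(\hbar^{k/2})$ for $P\in\D_k$. Estimates for $P\Pi$ therefore make sense for $P\in\hat\D$: they are understood to hold for all sufficiently high truncations. From \eqref{eq-box} we get $\Pi\square\Pi\ge-O(\hbar^{3/2})$, hence $\square\ge-\hbar/4$.

We also have $\Hi_\hbar\ne0$. Indeed, in rescaled normal coordinates and radial gauge, $\square/\hbar$ converges on compact sets to the corresponding operator on $\C^n$, which annihilates a Gaussian. A cut-off Gaussian then has Rayleigh quotient less than $1/2$.

\subsection{The formal Landau level}

Let $\cS$ be the completion of $\A^0_M(\W/\bar\I)[\hbar^{-1}]$ for the weight filtration, with filtration steps $\cS_k$. The operator
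\[
\mathsf D s=Ds-\frac i\hbar\gamma\star s=\nabla s-\frac i\hbar s\star\gamma
\]
on $\W$ preserves the right ideal $\bar\I$, so it acts on $\cS$. It commutes with right multiplication by the flat sections $\hat f$. By \eqref{eq-curv}, its square is left multiplication by $\frac i\hbar(\omega_\hbar+R)$. On $\cS$ this equals $2\pi i\kappa$, by \eqref{eq-oneloop}. Hence $\p_X\mapsto i\hbar\mathsf D_X$ makes $\cS$ a filtered $\hat\D$-module, with a commuting right action of the star product algebra.

The space $\gr\cS$ consists of fiberwise polynomials in $z$ and $\hbar^{\pm1}$. On it $\p_X$ acts as right multiplication by $\omega(y,X)$. So the generators $\p_X$ for $X=\partial/\partial z^j$ and $X=\partial/\partial\bar z^j$ act as $-i\hbar\,\partial/\partial z^j$ and $iz^j$ respectively, and $\square$ acts as $\hbar\sum z^j\partial/\partial z^j$.

By \eqref{eq-rel}, functions are central in $\gr\D$, and $\gr\D$ is spanned by normally ordered monomials $\hbar^jf\,a^*\cdots a^*a\cdots a$. It follows that the action identifies $\gr\D$ with the algebra of fiberwise polynomial differential operators in $z$, with $\hbar$ inverted.

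\begin{lem}
There are $v\in1+\cS_1$ and $h\in\hbar^2C^\infty(M)[[\hbar]]$ with $\square v=v\star\hat h$.
\end{lem}
\begin{proof}
Start with $v=1$ and $h=0$, for which the error lies in $\cS_3$. Suppose that it lies in $\cS_{k+2}$ with $k\ge1$. Its leading components of positive degree in $z$ are removed by changing $v$ in weight $k$. A component of degree zero occurs only for even $k$, and is removed by adding a multiple of $\hbar^{1+k/2}$ to $h$.
\end{proof}

Let $\K\subset\hat\D$ be the annihilator of $v$. It is a closed left ideal, and $\K\square\subset\K$.

\begin{lem}\label{lem-formal}
\begin{enumerate}
\item There are $a'_\alpha\equiv a_\alpha\pmod{\hat\D_2}$ with $\K\cap\hat\D_k=\sum\hat\D_{k-1}a'_\alpha$ for all $k$.
\item There is a $\C[[\hbar]]$-linear map $f\mapsto P_f\in f+\hat\D_1$, given in each weight by differential operators in $f$, with $P_1=1$ and $P_fv=v\star\hat f$. It satisfies $\K P_f\subset\K$, and modulo $\K$
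\[
P_fP_g\equiv P_{f\star g},\qquad\square\equiv P_h,\qquad[\square,P_f]\equiv P_{[h,f]_\star}.
\]
\item There is an automorphism $\tau=\mathrm{id}+O(\hbar)$ of $\star$, given by differential operators, with $P_{\tau f}^*\equiv P_{\tau\bar f}$ modulo $\K+\K^*$.
\end{enumerate}
\end{lem}
\begin{proof}
On associated graded spaces, the map $P\mapsto Pv$ is onto, its kernel is the left ideal generated by the $a_\alpha$, and it is bijective on the span of the monomials in the $a_\alpha^*$ alone. Successive approximation gives (1) and constructs $P_f$. The remaining assertions of (2) are checked by applying both sides to $v$.

For (3), we claim that every $P\in\hat\D_0$ is congruent to a unique $P_f$ modulo $\K+\K^*$. Existence follows by normal ordering and successive approximation. Each step is a differential operator in the coefficients of $P$.

For uniqueness, suppose that $P_f=A+A'$ with $A\in\K$, $A'\in\K^*$ and $f\ne0$. If $A$ has lower weight than $f$, the leading terms of $A$ and $A'$ cancel. They are then combinations of monomials $a_\alpha^*\cdots a_\beta$, which lift by (1) to $\K\cap\K^*$. Moving such a lift from $A$ to $A'$ raises both weights. After finitely many steps the leading term of $f$ lies in $\gr\K+\gr\K^*$, which is impossible.

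Define $f^\dagger=\bar f+O(\hbar)$ by $P_f^*\equiv P_{f^\dagger}$ modulo $\K+\K^*$. This subspace is stable under $*$, under right multiplication by $P_g$, and under left multiplication by $P_g^*$. Hence $f^{\dagger\dagger}=f$ and $(f\star g)^\dagger=g^\dagger\star f^\dagger$.

Write $\dagger=\sigma\circ\mathsf c$, where $\mathsf c$ is complex conjugation. Then $\sigma=\mathrm{id}+O(\hbar)$ is an automorphism with $\mathsf c\sigma\mathsf c=\sigma^{-1}$. The automorphism $\tau=\exp(\frac12\log\sigma)$ satisfies $\dagger\circ\tau=\tau\circ\mathsf c$.
\end{proof}

\subsection{Comparison}

\begin{prop}\label{prop-compare}
For $P\in\K$ we have $P\Pi\approx0$. For every $f$ we have $(1-\Pi)P_f\Pi\approx0$.
\end{prop}
\begin{proof}
We show by induction on $r\geq0$ that
\begin{equation}\label{eq-ind}
P\Pi=O(\hbar^{(k+r)/2})\qquad\text{for all $k$ and all }P\in\K\cap\hat\D_k .
\end{equation}
The case $r=0$ is known. Assume \eqref{eq-ind} for $r$, and put $T=a'_\alpha\Pi$. For $l\ge1$ the element $\square^la'_\alpha-a'_\alpha(\square-\hbar)^l$ belongs to $\K$, and its term of weight $2l+1$ vanishes. Therefore
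\begin{equation}\label{eq-syl}
\square^lT-T(\square-\hbar)^l\Pi=O(\hbar^{l+1+r/2}).
\end{equation}
We have $\square+\hbar\ge\frac34\hbar$, while $\square\le\frac12\hbar$ on $\Hi$. So the case $l=1$ and Lemma \ref{lem-sylvester} give $T=O(\hbar^{1+r/2})$. Then \eqref{eq-syl} gives $(\square/\hbar)^lT=O(\hbar^{1+r/2})$ for all $l$. By \eqref{eq-elliptic} and Lemma \ref{lem-formal}(1), this implies \eqref{eq-ind} for $r+1$. The first assertion follows.

In particular $\square\Pi\approx P_h\Pi=O(\hbar^2)$. Put $T_f=(1-\Pi)P_f\Pi$. By Lemma \ref{lem-formal}(2),
\[
\square T_f-T_f\square\Pi\approx T_{[h,f]_\star}.
\]
Since $\square\ge\hbar/2$ on the range of $1-\Pi$, Lemma \ref{lem-sylvester} gives $\|T_f\|\le C\hbar^{-1}\|T_{[h,f]_\star}\|$ up to a negligible error. As $[h,f]_\star$ is divisible by $\hbar^3$, iteration shows that $T_f\approx0$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm-main}]
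By Lemma \ref{lem-borel} there are continuous unital linear maps with $Q_\hbar(f)\approx\Pi P_{\tau f}\Pi$. These operators are $O(1)$. Lemma \ref{lem-formal} and Proposition \ref{prop-compare} give
\[
Q(f)Q(g)\approx\Pi P_{\tau f}P_{\tau g}\Pi\approx Q(f\star g),\qquad Q(f)^*\approx Q(\bar f).
\]
Replacing $Q(f)$ by $\frac12(Q(f)+Q(\bar f)^*)$, we obtain a realization of order $\infty$.

Now assume only $(\mathrm L_N)$, for a finite $N$. There are bounded real functions $t_j(\hbar)$ such that $\kappa+\hbar^{N-1}\sum t_j\eta_j$ has integral spherical periods. This is the level form of $\omega_\hbar+2\pi\hbar^N\sum t_j\eta_j$. Carry out the formal constructions above with the $t_j$ as parameters. In each weight they are polynomial in $t$, so all estimates are uniform for bounded $t$ and remain valid at $t=t(\hbar)$. By (F2), the star product with parameter $t$ agrees with $\star$ modulo $\hbar^{N+1}$. Thus $Q$ is a realization of $\star$ of order $N$.
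\end{proof}

\subsection{Consequences}

\begin{cor}
Let $2\le N\le\infty$ and $\Lambda=(0,1]$.
\begin{enumerate}
\item Some star product on $M$ has a realization of order $N$ over $\Lambda$ if and only if $\omega$ vanishes on $\pi_2(M)$.
\item The star product of class $[\omega]/2\pi\hbar$ has one if and only if, in addition, $\widetilde M$ is spin.
\end{enumerate}
\end{cor}
\begin{proof}
If $\int_S\omega\neq0$, the period in $(\mathrm L_2)$ takes values in $\frac12+\Z$ for arbitrarily small $\hbar$. If $\omega$ vanishes on $\pi_2(M)$, take $\omega_\hbar=\omega+\pi\hbar\,c_1(\nabla)$. For $\omega_\hbar=\omega$ the remaining condition is that $c_1(M)$ be even on $\pi_2(M)=H_2(\widetilde M;\Z)$.
\end{proof}

\begin{eg}
Let $M$ be the blow-up of $\C P^2$ at a point, with a line $L$ of area $2$ and exceptional curve $E$ of area $1$. The spherical class $L-2E$ has area $0$ and Chern number $1$. So the star product of class $[\omega]/2\pi\hbar$ has no realization of order $2$ along any sequence $\hbar\to0$.
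\end{eg}

\begin{rmk}
Condition $(\mathrm L_1)$ is empty, in agreement with \cite{Li}.
\end{rmk}

\section{The trace map and uniqueness}\label{sec-trace}

In this section all realizations have order $\infty$. We show that the trace map reconstructs a realization from its vacuum space at one point.

Fix $o\in M$ and a Darboux ball around it. We choose $J$ and both connections to be standard on this ball, and the forms $\omega_k$, $k\geq1$, to vanish there. Then $\gamma=\omega(y,dx)$ on the ball, and $\star$ is the Moyal product there.

We use the following results of \cite{Fedbook,NT}. There is a functional $\Tr:C^\infty(M)[[\hbar]]\to\C((\hbar))$ vanishing on commutators, given by a density in $\hbar^{-n}\A_M^{2n}[[\hbar]]$ which equals $(2\pi\hbar)^{-n}\omega^n/n!$ on the ball. It satisfies the algebraic index theorem
\[
\Tr(1)=\int_Me^\theta\hat A(M).
\]
In \cite{GLL} this functional is obtained by BV integration, and the formula by a one-loop computation.

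The map $f\mapsto\vev{\hat f}$ is a series $\mathrm{id}+O(\hbar)$ of differential operators. So there is a unique formal density $\mu$ with
\[
\Tr(f)=\int_M\vev{\hat f}\,\mu .
\]
On the ball these operators have constant coefficients, so $\mu=(2\pi\hbar)^{-n}\omega^n/n!$ there as well.

\subsection{Vacuum projections}

By Proposition \ref{prop-vacuum} and Lemma \ref{lem-ladder}, the bottom of the spectrum of $A_p$ is negligible, and so is every spectral value below $\frac23\hbar$. Hence the spectral projection $e_p$ of $A_p$ for $(-\infty,\hbar/2]$ is nonzero and smooth in $p$, with moderate derivatives. Lemma \ref{lem-ladder}(3) with $\lambda=0$ gives
\begin{equation}\label{eq-e}
Q(F)e\approx0\quad(F\in I),\qquad\text{hence}\qquad eQ(G)e\approx\vev{jG}\,e\quad(G\in\B).
\end{equation}
Taking $G=\bar F\star F$ shows that
\begin{equation}\label{eq-weight}
Q(F)e=O(\hbar^{k/2})\quad\text{if $jF$ has weight at least $k$}.
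\end{equation}
Proposition \ref{prop-wilson}(1), applied to a path and to its reverse, gives $U_ce_{c(0)}\approx e_{c(1)}U_c$.

Let $V=e_o\Hi$. By Proposition \ref{prop-wilson}(2), homotopic loops at $o$ act on $V$ in the same way, up to negligible errors and a phase that depends only on $\kappa$ and the homotopy. In this sense $V$ is an asymptotic projective representation of $\pi_1(M)$. Fix loops $\ell_1,\dots,\ell_r$ generating $\pi_1(M,o)$.

\begin{defn}
Let $Q,Q'$ be realizations of $\star$ over $\Lambda$. An \emph{intertwiner} is a moderate family $T:\Hi\to\Hi'$ with $TQ(f)\approx Q'(f)T$ for all $f$. The realizations are \emph{equivalent} if there is a unitary intertwiner.
\end{defn}

An intertwiner also satisfies $TQ(F)\approx Q'(F)T$, by Lemma \ref{lem-baire}. The spectral gap and Duhamel's formula then give $Te_p\approx e'_pT$ and $TU_c\approx U'_cT$.

\begin{thm}\label{thm-SvN}
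\begin{enumerate}
\item $Q$ and $Q'$ are equivalent if and only if there are unitaries $w:V\to V'$, extended by zero on $V^\perp$, with $wU_{\ell_k}\approx U'_{\ell_k}w$ for $k=1,\dots,r$.
\item We have $\int_Me\,\mu\approx1$. The space $\Hi$ is finite dimensional if and only if $V$ is, and in that case
\[
\frac{\dim\Hi}{\dim V}\approx\int_Me^\theta\hat A(M).
\]
\item Let $M$ be simply connected and let $(\mathrm L_N)$ hold for all $N$. Let $k_\hbar\approx[\kappa]$ be an integral class. There is a realization $Q^0$ of dimension $\int_Me^{k_\hbar}\,\mathrm{Td}(M)$ such that every realization $Q$ is equivalent to $Q^0\otimes1_V$.
\end{enumerate}
\end{thm}

The proof occupies the next two subsections.

\subsection{From the vacuum space to the Hilbert space}

\begin{lem}\label{lem-faithful}
An intertwiner $T$ with $Te_o\approx0$ is negligible.
\end{lem}
\begin{proof}
Using Wilson lines we see that $Te_p\approx0$ uniformly in $p$. If $T$ is not negligible, we may shrink $\Lambda$ and assume that $\|T\|\ge\hbar^k$ for some $k$. Put $S=1-T^*T/\|T\|^2$ and $B=S^2$. Then $S$ is an intertwiner from $Q$ to itself, $0\in\spec B$, and $Be_p\approx e_p$.

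By Lemma \ref{lem-ladder}(1) there are points $p=p_\hbar$ with $\lambda=\min\spec(A_p+B)\to0$. Take a unit vector $\psi$ with $(A_p+B-\lambda)\psi\approx0$. We have
\[
(A_p+B)^2\approx A_p^2+2SA_pS+B^2,
\]
and the negative part of $A_p$ is negligible. Thus, up to negligible errors,
\[
\|A_p^2\psi\|\le\|(A_p+B)A_p\psi\|\le|\lambda|\,\|A_p\psi\| .
\]
Lemma \ref{lem-ladder}(2) now gives $A_p\psi\approx0$. Hence $\psi\approx e_p\psi$ and $B\psi\approx\psi$. So $\lambda\to1$, a contradiction.
\end{proof}

\begin{prop}\label{prop-K}
Let $w=e_o'we_o$ be a bounded family with $wU_{\ell_k}\approx U'_{\ell_k}w$ for all $k$. Then there is an intertwiner $K_w$ with $K_we_o\approx w$. For $Q'=Q$ and $w=e_o$ we may take $K_w=\int_Me\,\mu$.
\end{prop}
\begin{proof}
\emph{Step 1: extension over $M$.} The phases attached to homotopies are the same for $Q$ and $Q'$, so $wU_\ell\approx U'_\ell w$ for every loop $\ell$ at $o$. Hence $w(p)=U'_cwU_c^{-1}$ is independent, up to $\approx$, of the path $c$ from $o$ to $p$. Choose smooth families of paths locally and glue by a partition of unity. We get a smooth function $w(p)$, with moderate derivatives, such that
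\begin{equation}\label{eq-w}
w\approx e'we,\qquad dw\approx\frac i\hbar\big(Q'(\Gamma)w-wQ(\Gamma)\big).
\end{equation}
The second formula follows from Proposition \ref{prop-wilson}(2), because the two scalar terms cancel. By the interpolation inequality, a negligible function with moderate derivatives has negligible derivatives, so these relations may be differentiated. Put
\[
K_w=\int_Mw\,\mu .
\]
If $w=e_o$, then $w(p)\approx e_p$.

\emph{Step 2: $K_w$ is an intertwiner.} Consider the bimodule
\[
\E=\A^0_M(\W/\I)\otimes_{C^\infty(M)[[\hbar]]}\A^0_M(\W/\bar\I),
\]
with generator $\mathbf e=1\otimes1$ and operators $\hbar D_X=\hbar\nabla_X+i[\gamma(X),-]$. For $a=jF$, $b=jG$ and $g\in C^\infty(M)$, set
\[
\Phi_w(a\,\mathbf e\,b)=Q'(F)\,w\,Q(G),\qquad\Phi_g(a\,\mathbf e\,b)=\vev{b\star\hat g\star a}.
\]
By \eqref{eq-e}, $\Phi_w$ is well defined up to $\approx$. Both maps take $\hbar D_X$ to $\hbar X$. For $\Phi_w$ this follows from \eqref{eq-w} and $j\circ d=D\circ j$. For $\Phi_g$ it follows from $D\hat g=0$ and $d\vev{a}=\vev{\nabla a}$. By \eqref{eq-weight}, both maps take elements of weight at least $k$ to $O(\hbar^{k/2})$.

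The space $\gr\E$ consists of fiberwise polynomials in $\bar z$, $z$ and $\hbar$. Modulo $\hbar$, the operators $\hbar D_X$ act on it as multiplication by linear forms, and all linear forms occur. So for a given $f$, successive approximation yields a series $\mathcal L$ of terms $\hbar^j\varphi\,(\hbar X_1)\cdots(\hbar X_l)$ with the following property. If $\mathcal L_k$ is the finite sum of its terms with $2j+l<k$, acting on $\E$ through $D$, then
\[
\hat f\,\mathbf e-\mathbf e\,\hat f\equiv\mathcal L_k\mathbf e\quad\text{modulo weight at least }k.
\]
Applying $\Phi_g$ gives $\vev{[\hat g,\hat f]_\star}=\mathcal L\vev{\hat g}$. Since $\Tr$ vanishes on commutators, $\int\mathcal L\vev{\hat g}\,\mu=0$ for all $g$. Thus the transpose of $\mathcal L$ annihilates $\mu$, and $\mathcal L_k^t\mu=O(\hbar^{k/2-n})$. Applying $\Phi_w$ and integrating, we obtain
\[
Q'(f)K_w-K_wQ(f)=\int_Mw\,\mathcal L_k^t\mu+O(\hbar^{k/2-n})=O(\hbar^{k/2-n})
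\]
for every $k$.

\emph{Step 3: normalization.} By Step 2, $K_we_o\approx\int e'_ow(p)e_o\,\mu$. Let $f$ be a real function equal to $1$ near $o$, with small support. Then $Q(1-f)e_o\approx0$, while $e_pQ(f)\approx0$ uniformly for $p$ outside a neighborhood of the support. So only a small neighborhood of $o$ contributes to the integral.

Use the linear coordinates $z$ of the ball, centered at $o$ and cut off near its boundary. Let $U_t$ be the Wilson line along the segment from $0$ to $t\zeta$. At the point $t\zeta$, the function $\Gamma_{t\zeta}(\zeta)$ has the same Taylor series as $i(\bar\zeta\cdot z-\zeta\cdot\bar z)$. By \eqref{eq-e},
\[
Q(z)U_te_o\approx t\zeta\,U_te_o,\qquad e_oQ(\bar z)\approx0 .
\]
Hence $\frac d{dt}e_oU_te_o\approx-\frac t\hbar|\zeta|^2e_oU_te_o$, so that $e_oU_1e_o\approx e^{-|\zeta|^2/2\hbar}e_o$. The same holds for $Q'$, and therefore
\[
e'_ow(\zeta)e_o\approx e^{-|\zeta|^2/\hbar}\,w .
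\]
Since $\omega=i\sum dz^j\wedge d\bar z^j$, this Gaussian has integral $1$ against $(2\pi\hbar)^{-n}\omega^n/n!$. Thus $K_we_o\approx w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-SvN}}

(1) If $K$ is a unitary intertwiner, take for $w$ the unitary part of $e_o'Ke_o:V\to V'$. Conversely, let $w$ be given and put $K=K_w$. Adjoints and products of intertwiners are intertwiners, so
\[
K^*Ke_o\approx e_oK^*Ke_o\approx w^*w=e_o .
\]
By Lemma \ref{lem-faithful}, $K^*K\approx1$. In the same way $KK^*\approx1$. The unitary part of $K$ is the required equivalence.

(2) Proposition \ref{prop-K} and Lemma \ref{lem-faithful} give $\int e\,\mu\approx1$. All the $e_p$ have rank $\dim V$. If this is finite, then $\int e\,\mu$ is invertible and of trace class, so $\Hi$ is finite dimensional. Taking traces gives $\dim\Hi/\dim V\approx\int\mu=\Tr(1)$, and we apply the index theorem.

(3) A realization $Q$ exists by Theorem \ref{thm-main}. Let $w$ be a rank one projection in $V$. There are no loops to check, so $K_w$ is defined. By Lemma \ref{lem-faithful}, $K_w^2\approx K_w\approx K_w^*$. Thus $K_w$ is negligibly close to an orthogonal projection. Compressing $Q$ to its range gives a realization $Q^0$ with one-dimensional vacuum space.

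By (1), any realization with vacuum space $V$ is equivalent to $Q^0\otimes1_V$. Finally $e^\theta\hat A(M)=e^{[\kappa]}\,\mathrm{Td}(M)$. By (2), the dimension of $Q^0$ is negligibly close to $\int e^{k_\hbar}\,\mathrm{Td}(M)$. This number is the index of a $\mathrm{Spin}^c$ Dirac operator, so the two integers agree for small $\hbar$. \qed

\appendix

\section{Asymptotic families of operators}

We collect three elementary facts used above.

\begin{lem}\label{lem-baire}
Let $T_\hbar$ be continuous linear or bilinear maps from $C^\infty(M)$ to Banach spaces. Suppose that $T_\hbar=O(\hbar^k)$ on each fixed argument. Then, for small $\hbar$, the maps $\hbar^{-k}T_\hbar$ are uniformly bounded with respect to some $C^m$ norm.
\end{lem}
\begin{proof}
For $l\geq1$, consider the set of arguments on which $\|T_\hbar\|\le l\hbar^k$ for all $\hbar\le1/l$. These sets are closed and cover a Fr\'echet space, so one of them has an interior point. Taking differences and rescaling gives the claim.
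\end{proof}

\begin{lem}\label{lem-borel}
Let $T_{k,\hbar}:C^\infty(M)\to B(\Hi_\hbar)$, $k\geq0$, be linear maps with $\|T_{k,\hbar}f\|\le C_k\hbar^{k/2}\|f\|_{C^{m_k}}$ for small $\hbar$. Then there are continuous linear maps $T_\hbar$ with
\[
T_\hbar f-\sum_{k<K}T_{k,\hbar}f=O(\hbar^{K/2})\qquad\text{for all $f$ and $K$}.
\]
If the $T_{k,\hbar}$ preserve $*$, so does $T_\hbar$. If $T_{k,\hbar}1=0$ for $k>0$, then $T_\hbar1=T_{0,\hbar}1$.
\end{lem}
\begin{proof}
Let $S_\rho$ be the projection onto the eigenfunctions of the Laplacian of $M$ with eigenvalue at most $\rho$. Its norm from $C^0$ to $C^m$ grows polynomially in $\rho$. Choose $\delta_k>0$ and $\hbar_k\downarrow0$ such that
\[
\|T_{k,\hbar}S_{\hbar^{-\delta_k}}f\|\le\hbar^{k/2-1}\|f\|_{C^0}\qquad\text{for }\hbar\le\hbar_k .
\]
Let $T_\hbar$ be the finite sum of the maps $T_{k,\hbar}S_{\hbar^{-\delta_k}}$ with $\hbar\le\hbar_k$. The terms with $k\ge K+2$ contribute $O(\hbar^{K/2})$. In each of the others we may drop the projection, because $f-S_{\hbar^{-\delta_k}}f$ is negligible in $C^\infty(M)$.
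\end{proof}

\begin{lem}\label{lem-sylvester}
Let $A\ge a$ be self-adjoint, and let $B\le b<a$ be bounded and self-adjoint. Let $T$ be bounded, with range in the domain of $A$. Then $\|T\|\le\|AT-TB\|/(a-b)$.
\end{lem}
\begin{proof}
We have $T=\int_0^\infty e^{-tA}(AT-TB)e^{tB}\,dt$.
\end{proof}

\end{document}
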